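\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{roughA}{Rough Version of Nonvanishing Theorem}
\newtheorem*{roughB}{Rough Version of Localization Theorem}
\theoremstyle{definition}
\newtheorem*{conventions}{Basic Conventions}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\X}{\mathfrak X}
\newcommand{\one}{\mathbf 1}
\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\gr}{\on{gr}}
\newcommand{\tr}{\on{tr}}
\newcommand{\re}{\on{Re}}
\newcommand{\can}{\mu^{\on{can}}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

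\begin{document}

\title[Localization for Quiver Varieties of Arbitrary Type]{Localization for Quantized Quiver Varieties of Arbitrary Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McGerty and Nevins gave an effective condition under which quantum Hamiltonian reduction kills all unstable $\D$-modules. For an arbitrary quiver and generic stability condition, we give an effective condition under which it kills nothing else. The result is an explicit Beilinson--Bernstein equivalence for every quantized Nakajima quiver variety. For Nakajima's varieties attached to a weight of an integrable highest weight module over any symmetric Kac--Moody algebra, the criterion is necessary and sufficient at integral parameters, provided the weight is interior to its simple root strings.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Introduction}
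The Beilinson--Bernstein theorem \cite{BB} has two halves: global sections are exact at dominant weights, and they kill no nonzero $\D$-module if the weight is also regular. McGerty and Nevins \cite{MN} proved an effective analogue of the first half for quantum Hamiltonian reductions. An equivalence of categories needs the second half too. For that they rely on a finiteness hypothesis from \cite{MN1}, essentially finite global dimension of the quantized algebra, which is usually as hard to check as the equivalence.

For Nakajima quiver varieties, Bezrukavnikov and Losev \cite{BL} conjectured that localization holds exactly off certain hyperplanes; see also \cite[\S1.3]{Lo2}. Localization theorems are known for Hilbert schemes \cite{GS,KR}, hypertoric varieties \cite{BK} and Gieseker spaces \cite{Lo1}. The strongest result is that of Losev \cite{Lo2}, who proves the conjecture in finite and affine type $A$ using a torus with finitely many fixed points and a tilting bundle with a rank one summand. A general quiver variety has no such torus. For wild quivers the general results assert localization only for sufficiently ample parameters, with no bound \cite{BPW,BL}.

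We prove an effective second half for all quivers. Loops are allowed, and the moment map need not be flat.

\begin{roughA}
Suppose that the twist $c$ avoids an explicit list of hyperplanes. Then every $c$-twisted equivariant $\D$-module whose singular support contains a stable point has a nonzero invariant vector.
\end{roughA}

\begin{roughB}
Let $\X$ be Nakajima's variety attached to a weight $\lambda$ of an integrable highest weight module over a symmetric Kac--Moody algebra. Let $k_i$ be maximal such that $\lambda+k_i\alpha_i$ is a weight. Localization holds whenever the suitably normalized parameter $a$ satisfies $\re a_i\geq k_i$ for all $i$. If $a$ is integral and $\lambda$ is interior to its simple root strings, it holds for no other $a$.
\end{roughB}

We do not prove the whole conjecture of \cite{BL}. For nonintegral parameters, or for other stability conditions, our list may contain more hyperplanes than the conjecture predicts.

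\subsection{Precise Statement of Results}\label{statements}
Let $Q$ be a finite quiver with vertex set $I$, arrows $e:s(e)\to t(e)$, and $g_i$ loops at $i$. Its Cartan matrix is $C_{ij}=2\delta_{ij}-\#\{i\to j\}-\#\{j\to i\}$. Write $\epsilon_i$ for the standard basis of $\Z^I$, and $(\alpha,\alpha')=\alpha\cdot C\alpha'$; this form is even. Fix graded vector spaces $V,F$ of dimensions $v\in\Z_{>0}^I$, $w\in\Z_{\geq0}^I$, and put
\[
W=\bigoplus_e\Hom(V_{s(e)},V_{t(e)})\oplus\bigoplus_i\Hom(F_i,V_i),\quad
G=\prod_i GL(V_i),\quad u=w-Cv.
\]
Determinants and traces identify the characters of $G$ with $\Z^I$ and those of $\fg$ with $\C^I$.

Write a point of $T^*W$ as $x=(X_e,Y_e,p_i,q_i)$, with $p_i:F_i\to V_i$ and $q_i:V_i\to F_i$. A \emph{subrepresentation} of $x$ will mean a graded subspace of $V$ stable under $X,Y$ and killed by $q$. A \emph{quotient} will mean $V/V'$, where $V'$ is graded, stable under $X,Y$, and contains the image of $p$. Call $\theta\in\R^I$ \emph{generic} if $\theta\cdot\alpha\neq0$ for all integer vectors $0<\alpha\leq v$. Fix a generic $\theta\in\Z^I$, and assume that the smooth variety $\X=\mu^{-1}(0)/\!\!/_\theta G$ is nonempty.

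Let $\D=\D(W)$. As in \cite{MN}, the \emph{canonical quantum comoment map} is $\can(\xi)=\wt\xi-\frac12\tr_W(\xi)$, where $\wt\xi$ is the infinitesimal action on functions. For $c\in\C^I$, a \emph{$(G,c)$-module} is a finitely generated $\D$-module with a compatible rational $G$-action whose derivative is $\can+c$. Put
\[
M_c=\D/\D(\can+c)(\fg),\qquad U_c=M_c^G.
\]
Call $M$ \emph{unstable} if its singular support $SS(M)$ has no $\theta$-semistable point. Let $\cE(c)$ be the quotient of the category of $(G,c)$-modules by the unstable ones. This is the category of coherent modules over the quantization $\mathcal W(c)$ of $\X$; see \cite[\S2]{BL}. We say that \emph{localization holds} if $\Gamma_c=\Hom_{\cE(c)}(M_c,-)$ is an equivalence onto the finitely generated $\Gamma(\mathcal W(c))$-modules.

Two more pieces of data enter the criterion. First, put
\[
a^{\pm}=\pm c-\tfrac12u,
\]
and call $\alpha$ \emph{integral} if $a^+\cdot\alpha\in\Z$, or equivalently $a^-\cdot\alpha\in\Z$. Second, if $g_i=0$, let $k_i^+$ (respectively $k_i^-$) be the largest $k$ for which some stable point of $\mu^{-1}(0)$ has a subrepresentation (respectively quotient) of dimension $k\epsilon_i$. If $g_i>0$, put $k_i^\pm=0$. Thus $0\leq k_i^\pm\leq v_i$, and $k_i^\pm=0$ when $\pm\theta_i<0$.

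\begin{thm}\label{main}
Suppose that for every integral $0<\alpha\leq v$, with $\pm$ the sign of $\theta\cdot\alpha$,
\begin{equation}\tag{N}\label{N}
a^\pm\cdot\alpha\geq k^\pm\cdot\alpha.
\end{equation}
Then:
\begin{enumerate}
\item[(i)] Every $(G,c)$-module $M$ with $M^G=0$ is unstable.
\end{enumerate}
Suppose that for the same $\alpha$ and signs we also have
\begin{equation}\tag{V}\label{V}
(a^\pm+u)\cdot\alpha+\tfrac12(\alpha,\alpha)>0.
\end{equation}
Then:
\begin{enumerate}
\item[(ii)] $M^G=0$ if and only if $M$ is unstable. Localization holds, $U_c=\Gamma(\mathcal W(c))$, and $U_c$ has finite global dimension.
\end{enumerate}
\end{thm}

\begin{corollary}\label{gldim}
The algebra $U_c$ has finite global dimension off a finite set of hyperplanes. Namely, it suffices that every integral $0<\alpha\leq v$ satisfy
\[
|c\cdot\alpha|\geq\max\big\{(v+\tfrac12u)\cdot\alpha,\ 1-\tfrac12u\cdot\alpha-\tfrac12(\alpha,\alpha)\big\}.
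\]
\end{corollary}

For Nakajima's stability condition $\theta^+=(1,\dots,1)$, a point is stable when the image of $p$ generates $V$. Here one can drop \eqref{V}, and there is a converse.

\begin{thm}\label{sharp}
Let $\theta=\theta^+$, and write $a=a^+$, $k=k^+$.
\begin{enumerate}
\item[(i)] The conclusions of Theorem \ref{main} hold if $a\cdot\alpha\notin k\cdot\alpha+\Z_{<0}$ for all $0<\alpha\leq v$. In particular, they hold if $\re a_i\geq k_i$ for all $i$.
\item[(ii)] Localization fails if, for some $i$, we have $k_i>\max(0,-u_i)$ and $a_i\in k_i+\Z_{<0}$.
\end{enumerate}
\end{thm}

If $Q$ has no loops, let $L(\omega)$ be the irreducible module of highest weight $\omega=\sum w_i\omega_i$ over its Kac--Moody algebra, and let $\lambda=\omega-\sum v_i\alpha_i$. By \cite[\S\S4, 10]{Na}, the $\alpha_i$-string of weights through $\lambda$ runs from $\lambda+k_i\alpha_i$ to $\lambda-(k_i+u_i)\alpha_i$. So Theorem \ref{sharp} gives:

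\begin{corollary}\label{KM}
Let $Q$ be any quiver without loops and let $\theta=\theta^+$. Suppose that $\lambda\pm\alpha_i$ are weights of $L(\omega)$ for all $i$. For $a\in\Z^I$, localization holds if and only if $a_i\geq k_i$ for all $i$.
\end{corollary}

\subsection{Methods}
Following \cite{BL,Lo1}, we pass to a slice, where a counterexample $M$ has finite $G$-multiplicities. If $(M\otimes U)^G=0$ for a $G$-module $U$, then $N=(M\otimes U\otimes V)^G$ is a finite-dimensional representation of the doubled quiver satisfying a deformed preprojective relation. Constructions of this kind go back to \cite{Ho,EGGO}, and taking the trace of the relation is a device of \cite{CBH}.

The new point is to play this trace against stability: the dimension vector of $N$ is a sum of dimension vectors of subrepresentations of general points of $SS(M)$. We apply both facts to a smallest $G$-type of $M$, in the spirit of Vogan's lowest $K$-types \cite{Vo}. We minimize only over types with at most $k_i^+$ positive and $k_i^-$ negative entries at each vertex without loops, and this restriction is what makes the bound sharp. As in \cite{BL}, only integral walls matter; we deduce the form of this principle that we need from \cite{MN}.

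Section \ref{prelim} collects background and Section \ref{slices} carries out the passage to slices. The trace argument is in Section \ref{trace} and the integrality of walls in Section \ref{walls}. Section \ref{proofs} proves the theorems, and Section \ref{examples} gives examples.

\section{Preliminaries}\label{prelim}

\begin{conventions}
The ground field is $\C$. Singular supports refer to the Bernstein filtration unless we say otherwise. A \emph{reduced datum} is a triple $(Q,v,w)$ for which $W$ is replaced by its subspace where all loops are traceless. The notation of Section \ref{statements} applies to reduced data with the same formulas for $C$, $u$ and $a^\pm$; we do not require them to have stable points. This section covers both kinds of data.
\end{conventions}

\subsection{Stability and Duality}\label{duality}
For $\theta\in\mathbb Q^I$, King's criterion \cite{Ki} says that $x$ is $\theta$-semistable if and only if $\theta$ is nonnegative on the dimension vectors of its subrepresentations and nonpositive on those of its quotients. If $\theta$ is generic, semistable points are stable and have trivial stabilizer.

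After choosing bases, $(X,Y,p,q)\mapsto(Y^T,-X^T,q^T,-p^T)$ is a linear symplectic automorphism of $T^*W$ that intertwines the actions of $g$ and $(g^T)^{-1}$. It induces an automorphism of $\D$. This is compatible with $\can$, which is the symmetrization of the classical comoment map. We obtain a \emph{duality} that replaces $(c,\theta)$ by $(-c,-\theta)$. It exchanges $a^+$ with $a^-$, the module $V_i$ with $V_i^*$, and subrepresentations with quotients.

\subsection{Equivariant Modules}\label{equivariant}
For a finite-dimensional $G$-module $U$, put
\[
M(U)=(M\otimes U)^G.
\]
Call $M$ \emph{admissible} if all $M(U)$ are finite-dimensional. For $\chi\in\Z^I$, the twist $M\otimes\chi$ is a $(G,c+\chi)$-module with invariants $M(\chi)$. Every $\D$-submodule of a $(G,c)$-module is $G$-stable, because $G$ is connected.

\begin{lemma}\label{ample}
Let $\theta\in\Z^I$ be generic. If $M$ is unstable, then $M(n\theta)=0$ for all $n\gg0$. Otherwise $M(n\theta)\neq0$ for all $n\gg0$. The same holds for singular supports defined by the order filtration.
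\end{lemma}
\begin{proof}
Choose a $G$-stable good filtration. Then $\gr M\cong M$ as $G$-modules, and $\gr M$ descends from the stable part of $\mu^{-1}(0)$ to a coherent sheaf $\mathcal F$ on $\X$. For $n\gg0$ we have $(\gr M)(n\theta)=H^0(\X,\mathcal F\otimes\mathcal O(n\theta))$, and $\mathcal O(\theta)$ is ample.
\end{proof}

The functor $M\mapsto M^G=\Hom(M_c,M)$ is exact, and its left adjoint $M_c\otimes_{U_c}-$ is a right inverse. It therefore identifies $U_c$-mod with the quotient by its kernel. If it kills the unstable modules, it coincides with $\Gamma_c$. If its kernel consists exactly of the unstable modules, localization holds. In that case $U_c=\Gamma(\mathcal W(c))$ has finite global dimension, since $\X$ is smooth (cf.\ \cite[\S1.3]{Lo2}).

\subsection{Kirwan--Ness Strata}
For a rational cocharacter $\beta$ of $G$, let $|\beta|^2$ be the sum of the squares of its weights on $V$. Fix $\theta\in\mathbb Q^I$. An unstable point $x$ lies in the Kirwan--Ness (KN) stratum $S_\beta$ labelled by the conjugacy class of the $\beta$ that minimizes $\theta(\beta)+\frac12|\beta|^2$, subject to the existence of $\lim_{t\to0}\beta(t)x$. There are finitely many strata.

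Let $\alpha_b$ be the dimension vector of the weight $b$ subspace of $\beta$, and write $|\alpha|=\sum\alpha_i$. A nonzero weight can be varied slightly without destroying the limit. Hence
\begin{equation}\label{slope}
\theta\cdot\alpha_b=-b|\alpha_b|\quad(b\neq0),\qquad\text{and so}\qquad\theta(\beta)=-|\beta|^2.
\end{equation}
We use the main technical result of \cite{MN} in the following form.

\begin{thm}[{\cite[Theorem 6.6]{MN}}]\label{MNthm}
Suppose $G$ acts effectively. Let $M$ be a $\theta$-unstable $(G,c)$-module generated by a nonzero invariant vector. Take $\beta$ of least length such that $S_\beta$ meets $SS(M)$, and rescale it to be integral. Then
\[
c(\beta)\in\tfrac12\sum_{\psi}|\psi(\beta)|-\sum_{\gamma(\beta)>0}\gamma(\beta)+\Z_{\geq0},
\]
where $\psi$ runs over the weights of $W$ and $\gamma$ over the roots of $G$.
\end{thm}

Let $\one_\alpha$ be a cocharacter with weight $1$ on a graded subspace of dimension $\alpha$ and weight $0$ on a complement. For $\beta=\pm\one_\alpha$ the shift in the theorem is $\frac12\big(w\cdot\alpha-(\alpha,v-\alpha)\big)=\frac12\big(u\cdot\alpha+(\alpha,\alpha)\big)$. The conclusion then reads
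\begin{equation}\label{resonance}
a^\pm\cdot\alpha-\tfrac12(\alpha,\alpha)\in\Z_{\geq0}.
\end{equation}

\section{Slices and Admissible Modules}\label{slices}

\subsection{Local Data}
We recall the local structure of quiver varieties from \cite[\S4]{CB2} and \cite[\S2.1]{BL}. A point $x\in\mu^{-1}(0)$ with closed orbit is a direct sum
\[
x=x_\infty\oplus\bigoplus_{l\in\wh I}x_l\otimes\C^{\wh v_l}.
\]
Here $x_\infty$ carries the framing, and the $x_l$ are distinct simple modules over the preprojective algebra, of dimensions $\gamma_l$. The stabilizer of $x$ is $\wh G=\prod GL(\wh v_l)$. The symplectic slice at $x$ is the sum of a trivial $\wh G$-module and $T^*\wh W$, for a reduced datum $(\wh Q,\wh v,\wh w)$ with
\[
\wh C_{ll'}=(\gamma_l,\gamma_{l'}),\qquad\wh u_l=u\cdot\gamma_l.
\]
We call this a \emph{local datum}; finitely many occur. The fiber of $\mu^{-1}(0)\to\mu^{-1}(0)/\!\!/G$ through $x$ is $G\times_{\wh G}\wh{\mathcal N}$, where $\wh{\mathcal N}$ is the null cone of $\wh\mu^{-1}(0)$. If $\wh Q$ has no loop at $l$, then $\gamma_l=\epsilon_i$ for a vertex $i$ of $Q$ without loops \cite[Theorem 1.2]{CB1}.

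We restrict characters from $G$ to $\wh G$ without changing their names. Put $\iota(\alpha)=\sum\alpha_l\gamma_l$. Then $\iota(\wh v)\leq v$, and $\iota$ preserves $(\alpha,\alpha)$ and the pairings with $u$, $c$ and $\theta$. In particular $\theta$ stays generic, and $\alpha$ is integral if and only if $\iota(\alpha)$ is.

\begin{lemma}\label{localsocle}
Let $y\in\wh{\mathcal N}$ be stable, and let $l$ be a vertex without loops, with $\gamma_l=\epsilon_i$. If $y$ has a subrepresentation (respectively quotient) of dimension $m\epsilon_l$, then $m\leq k_i^+$ (respectively $m\leq k_i^-$).
\end{lemma}
\begin{proof}
A $\wh G$-semi-invariant of weight $n\theta$ that is nonzero at $y$ gives a $G$-semi-invariant on $G\times_{\wh G}\wh{\mathcal N}$, and this extends to $\mu^{-1}(0)$. So $[1,y]$ is stable. The hypothesis provides a cocharacter $\pm\one_{m\epsilon_l}$ with a limit at $y$, hence at $[1,y]$. As a cocharacter of $G$ it is $\pm\one_{m\epsilon_i}$.
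\end{proof}

\subsection{Reduction to Admissible Modules}
The space $B_{c,\chi}=M_c(\chi)$ is a $(U_{c+\chi},U_c)$-bimodule. Its elements map $M^G$ to $M(\chi)$ for every $(G,c)$-module $M$. Let $J_{c,\chi}\subseteq U_c$ be the image of $B_{c+\chi,-\chi}\otimes B_{c,\chi}$ under multiplication.

For each $x$ as above, \cite[\S\S3, 4]{BL} provides an exact restriction functor $(-)_{\dagger,x}$ from Harish-Chandra bimodules over the algebras $U_c$ (written $\mathcal A^0_\lambda(v)$ there) to Harish-Chandra bimodules over the algebras $\wh U_c$ of the local datum. It has the following properties.
\begin{enumerate}
\item It respects tensor products, and it takes the $B_{c,\chi}$, with their multiplication maps, to the $\wh B_{c,\chi}$. No shift of $c$ occurs, because we use $\can$.
\item If $B\neq0$ and $x$ is a general point of a component of the associated variety of $B$, then $B_{\dagger,x}$ is nonzero and finite-dimensional.
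\end{enumerate}

\begin{prop}\label{reduction}
Suppose that some $(G,c)$-module $M$ has $M^G\neq0$ and $M(\chi)=0$. Then for some local datum there is a simple admissible $(\wh G,c)$-module with the same two properties.
\end{prop}
\begin{proof}
The ideal $J_{c,\chi}$ kills $M^G$, so it is proper. By (1) and (2), the algebra $\wh U_c/\wh J_{c,\chi}$ is nonzero and finite-dimensional for some $x$. Let $L$ be a simple module over it, and let $\wh M$ be a simple quotient of $\wh M_c\otimes_{\wh U_c}L$. Then $\wh M^{\wh G}=L$. Each $\wh M_c(U)$ is a finitely generated right $\wh U_c$-module, by finite generation of modules of covariants. So $\wh M$ is admissible.

If $\wh M(\chi)$ were nonzero, simplicity would give $\wh M(\chi)=\wh B_{c,\chi}L$ and $L=\wh B_{c+\chi,-\chi}\wh M(\chi)$. Then $L=\wh J_{c,\chi}L=0$, which is absurd.
\end{proof}

\section{A Trace Identity for Isotypic Components}\label{trace}
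In this section the datum is reduced and $M$ is a simple admissible $(G,c)$-module.

\subsection{The Preprojective Relation}
Regard $X_e,p_i$ as matrices of coordinate functions, and $Y_e,q_i$ as the transposed matrices of partial derivatives. For a loop $e$ at $i$ both matrices are traceless, so that
\begin{equation}\label{loopbracket}
[(Y_e)_{m'n'},(X_e)_{mn}]=\delta_{mn'}\delta_{m'n}-v_i^{-1}\delta_{mn}\delta_{m'n'}.
\end{equation}
For other arrows the last term is absent. These matrices are $G$-invariant. Thus, for any $G$-module $U$, the $X_e$ and $Y_e$ make $\bigoplus_iM(U\otimes V_i)$ a representation of the doubled quiver, and $q_i$ maps $M(U\otimes V_i)$ to $M(U)\otimes F_i$. Put
\[
\Theta_i=p_iq_i+\sum_{t(e)=i}X_eY_e-\sum_{s(e)=i}Y_eX_e,\qquad
\Omega_i=\sum_{m,n}E_{mn}\otimes E_{nm}\in\on{End}_G(U\otimes V_i),
\]
where the $E_{mn}$ are the matrix units of $\mathfrak{gl}(V_i)$.

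\begin{lemma}\label{relation}
On $M(U\otimes V_i)$ we have $\Theta_i=a_i^++g_i/v_i+\Omega_i$.
\end{lemma}
\begin{proof}
The element $\can(E_{mn})$ is the symmetrization of $-(\Theta_i)_{nm}$. When we reorder it, the framing contributes $w_i/2$, an arrow joining $i$ to $j\neq i$ contributes $v_j/2$, and a loop contributes $v_i-v_i^{-1}$. Hence
\[
\can(E_{mn})=-(\Theta_i)_{nm}-\big(\tfrac12u_i+v_i-g_i/v_i\big)\delta_{mn}.
\]
Invariant vectors in $M\otimes U\otimes V_i$ are killed by $\can(E_{mn})+c_i\delta_{mn}+E^U_{mn}+E^{V_i}_{mn}$. Multiply on the left by $E^{V_i}_{nm}$, sum over $m,n$, and use $\sum E_{nm}E_{mn}=v_i$.
\end{proof}

\begin{lemma}\label{swap}
Suppose $g_i>0$. The exchange $\sigma$ of the last two factors has trace $v_i^{-1}\dim M(U\otimes V_i\otimes V_i)$ on $M(U\otimes V_i\otimes V_i)$.
\end{lemma}
\begin{proof}
For a loop $e$ at $i$, let $Y_e$ act through one factor and $X_e$ through the other. By \eqref{loopbracket} their commutator is $\sigma-v_i^{-1}$, and a commutator has trace zero.
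\end{proof}

\subsection{Positivity from the Singular Support}
\begin{defn}
Let $\Sigma^+(M)$ be the set of $\eta\in\R^I$ for which there is a point $x\in SS(M)$ such that $\eta\cdot\dim y\geq0$ for every subrepresentation $y$ of $x$. Define $\Sigma^-(M)$ in the same way using quotients.
\end{defn}

\begin{lemma}\label{cone}
Suppose $M(U)=0$, and let $N_i=M(U\otimes V_i)$. Then $\sum_i\eta_i\dim N_i\geq0$ for all $\eta\in\Sigma^+(M)$.
\end{lemma}
\begin{proof}
Having a subrepresentation of given dimension is a closed condition. So there are a component $\Lambda$ of $SS(M)$ and a dense open subset $\Lambda^\circ\subseteq\Lambda$ such that $\eta$ is nonnegative on all subrepresentations of all points of $\Lambda^\circ$. Let $\mathfrak p$ be the ideal of $\Lambda$, and let $S$ be the set of homogeneous polynomials outside $\mathfrak p$.

Choose a good filtration of $M$. Algebraic microlocalization \cite{AVV} gives a $\D$-module $M_S$ with an exhaustive separated $\Z$-filtration, and a filtered map $M\to M_S$ whose associated graded map is the localization $\gr M\to S^{-1}\gr M$. This map is nonzero. Since $M$ is simple, it is injective.

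Filter $N=\bigoplus N_i$ as a subspace of $M_S\otimes U\otimes V$. The operators $X,Y,q$ have degree one. Thus $\gr N\subseteq S^{-1}\gr M\otimes U\otimes V$ is a representation of the doubled quiver, of the same dimension as $N$, on which the arrows act by the matrices of coordinate functions on $T^*W$. It is killed by $q$, because $M(U)=0$.

The powers of $\mathfrak p$ give a finite filtration of $S^{-1}\gr M$. Its quotients are free over the graded field $S^{-1}\C[\Lambda]$. So $\gr N$ is filtered by representations whose successive quotients embed in $\C(\Lambda)^m\otimes V$, for various $m$, and are killed by $q$ there. A finite-dimensional space of rational functions is separated by its values at finitely many points of $\Lambda^\circ$. Hence each successive quotient embeds in a finite direct sum of points of $\Lambda^\circ$, inside the kernel of $q$. It follows that $\dim N$ is a sum of dimension vectors of subrepresentations of such points.
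\end{proof}

\subsection{Smallest Types}
Write $U_\nu=\bigotimes_iU_{\nu_i}$ for the irreducible $G$-module with highest weights $\nu_i=(\nu_{i1}\geq\dots\geq\nu_{iv_i})$, and put $\|\nu\|=\sum|\nu_{ij}|$. Fix $r^+,r^-\in\Z_{\geq0}^I$ that vanish at all vertices with loops. Call $\nu$ \emph{allowed} if, whenever $g_i=0$, the weight $\nu_i$ has at most $r_i^+$ positive and at most $r_i^-$ negative entries. There is no condition at vertices with loops.

\begin{prop}\label{propagation}
Suppose that $\re a^\pm-r^\pm\in\Sigma^\pm(M)$ for both signs. If $M^G=0$, then $M(U_\nu)=0$ for every allowed $\nu$.
\end{prop}
\begin{proof}
Otherwise choose an allowed $\nu$ with $M(U_\nu)\neq0$ and $\|\nu\|$ minimal. Then $\nu\neq0$. By duality we may assume that $\nu_{i_0}$ has a positive entry for some $i_0$. Lower the last such entry by $1$ to get an allowed weight $\nu'$. Let $m_i$ and $-n_i$ be the sums of the positive and of the negative entries of $\nu'_i$, and put
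\[
U=\bigotimes_{g_i=0}U_{\nu_i'}\ \otimes\ \bigotimes_{g_i>0}\big(V_i^{\otimes m_i}\otimes(V_i^*)^{\otimes n_i}\big).
\]
All constituents of $U$ are allowed and have norm less than $\|\nu\|$. So $M(U)=0$.

Let $N_i=M(U\otimes V_i)$. We have $q_iN_i=0$ and $\tr X_eY_e=\tr Y_eX_e$, so
\begin{equation}\label{tracezero}
\sum_i\tr(\Theta_i|N_i)=0.
\end{equation}
We claim that
\begin{equation}\label{bound}
\tr(g_i/v_i+\Omega_i\,|\,N_i)\geq-r_i^+\dim N_i,\quad\text{with strict inequality for }i=i_0.
\end{equation}

Suppose first that $g_i=0$. The constituents of $U_{\nu_i'}\otimes V_i$ arise by raising one entry $\nu'_{ij}$ by $1$, subject to dominance, and $\Omega_i$ acts on such a constituent by $\nu'_{ij}-j+1$. If $\nu'_{ij}<0$, the resulting $G$-types are allowed and have norm less than $\|\nu\|$, so they contribute nothing to $N_i$. If $\nu'_{ij}\geq0$, dominance forces the first $j-1$ entries of $\nu'_i$ to be positive. Then $j\leq r_i^++1$, and the eigenvalue is at least $-r_i^+$. For $i=i_0$ the constituent $U_{\nu_i}$ does contribute. It has $j\leq r_i^+$, so its eigenvalue exceeds $-r_i^+$.

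Suppose next that $g_i>0$, so $r_i^+=0$. Then $\Omega_i$ is the sum of the $m_i$ exchanges of the last factor with another factor $V_i$, minus $n_i$ operators that contract the last factor with a factor $V_i^*$ and reinsert the identity. Each of the latter factors through $M(U')$, where $U'$ is $U$ with one factor $V_i^*$ removed. By minimality $M(U')=0$. By Lemma \ref{swap}, the left side of \eqref{bound} therefore equals $(g_i+m_i)v_i^{-1}\dim N_i$. This is nonnegative. It is positive for $i=i_0$, since $U_\nu\subseteq U\otimes V_{i_0}$. The claim follows.

Now \eqref{tracezero}, \eqref{bound} and Lemma \ref{relation} give $\sum_i(\re a_i^+-r_i^+)\dim N_i<0$. This contradicts Lemma \ref{cone}.
\end{proof}

The next lemma produces allowed types.

\begin{lemma}\label{existence}
Let $x\in SS(M)$ have trivial stabilizer. Suppose that, whenever $g_i=0$, its subrepresentations supported at $i$ have dimension at most $r_i^+$ and its quotients supported at $i$ have dimension at most $r_i^-$. Then $M(U_\nu)\neq0$ for some allowed $\nu$.
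\end{lemma}
\begin{proof}
Since $M$ is admissible, invariant polynomials of positive degree act nilpotently on $\gr M$. So $x$ lies in the null cone. In particular, every nonzero subrepresentation of $x$ contains a one-dimensional one, and dually for quotients.

Let $d_i^\pm=r_i^\pm$ if $g_i=0$, and $d_i^\pm=v_i$ otherwise. Put
\[
A=\bigoplus_i\Hom(V_i,\C^{d_i^+})\oplus\bigoplus_i\Hom(\C^{d_i^-},V_i).
\]
Choose $(q',p')\in A$ such that each $q'_i$ is injective on the largest subrepresentation supported at $i$, and each $p'_i$ maps onto the largest quotient supported at $i$. Then $q'$ kills no nonzero subrepresentation, and $p'$ has nonzero image in every nonzero quotient.

Suppose a cocharacter has a limit at $(x,q',p')$. Its positive weight spaces form a subrepresentation killed by $q'$, so it has no positive weights. Dually it has no negative weights. By the Hilbert--Mumford criterion, the orbit of $(x,q',p')$ is closed. This orbit is free and lies in the support of $\gr M\otimes\C[A]$. The restriction of that module to the orbit thus has nonzero invariants, and these lift because $G$ is reductive. So $M(U_\nu)\neq0$ for some constituent $U_\nu$ of $\C[A]$.

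By Cauchy's formula, $U_{\nu_i}$ occurs in $S_\kappa V_i\otimes S_{\kappa'}V_i^*$, for partitions $\kappa,\kappa'$ with at most $d_i^+$ and $d_i^-$ parts. Thus $\nu_i$ is $\kappa$ plus a weight of $S_{\kappa'}V_i^*$, and has at most $d_i^+$ positive entries. Dually it has at most $d_i^-$ negative entries.
\end{proof}

\section{Integrality of Walls}\label{walls}
We continue with a reduced datum. The sets $\Sigma^\pm(M)$ turn out to be bounded by integral walls only.

\begin{prop}\label{wall}
Let $M$ be a simple $(G,c)$-module with $M(\chi)\neq0$ for a character $\chi$. Fix a sign. Let $\xi\in\Sigma^\pm(M)$ be generic, and let $\eta\notin\Sigma^\pm(M)$. Then there is $0<\alpha\leq v$ with
\[
\xi\cdot\alpha>0>\eta\cdot\alpha\qquad\text{and}\qquad(a^\pm\pm\chi)\cdot\alpha-\tfrac12(\alpha,\alpha)\in\Z_{\geq0}.
\]
In particular $\alpha$ is integral.
\end{prop}
\begin{proof}
By duality and twisting we may take the sign to be $+$ and $\chi=0$. Write $\Sigma=\Sigma^+(M)$. It is a union of closed chambers of the arrangement $\{\alpha^\perp:0<\alpha\leq v\}$, and $\Sigma+\R_{\geq0}^I=\Sigma$.

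Take a minimal gallery from the chamber of $\xi$ to that of $\eta+t\xi$, where $t>0$ is small. It contains consecutive chambers $\mathsf C\subseteq\Sigma$ and $\mathsf C'\not\subseteq\Sigma$, separated by a hyperplane $H=\alpha_0^\perp$ with $\alpha_0>0$. Since $\Sigma$ is stable under adding positive vectors, $\alpha_0$ is positive on $\mathsf C$ and negative on $\mathsf C'$. Hence $\xi\cdot\alpha_0>0>\eta\cdot\alpha_0$. Choose a rational point $\theta_0$ in the relative interior of the common facet, and a rational $\theta'\in\mathsf C'$ close to $\theta_0$.

Enlarge the framing from $w$ to $w+v$, and consider
\[
M'=M\boxtimes\C\Big[\bigoplus_i\Hom(\C^{v_i},V_i)\Big].
\]
This is a $(G,c+\frac12v)$-module generated by an invariant vector. The vector $a^+$ is unchanged, and $G$ now acts effectively. The points of $SS(M')$ are the $(x,p',0)$ with $x\in SS(M)$ and $p'$ arbitrary. Such a point has the same subrepresentations as $x$, so it is $\theta'$-unstable. If $p'$ is invertible it has no nonzero quotients. Since $\theta_0\in\Sigma$, some point of $SS(M')$ is therefore $\theta_0$-semistable.

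Let $\beta_0$ be the KN cocharacter of that point with respect to $\theta'$. Then $\theta_0(\beta_0)\geq0$, and \eqref{slope} gives $|\beta_0|^2\leq(\theta_0-\theta')(\beta_0)$. Thus $|\beta_0|\to0$ as $\theta'\to\theta_0$. The same is true of a shortest $\beta$ for which $S_\beta$ meets $SS(M')$.

There are only finitely many dimension vectors. So for $\theta'$ close enough to $\theta_0$, \eqref{slope} forces $\theta_0\cdot\alpha_b=0$ for each nonzero weight $b$ of $\beta$. All these $\alpha_b$ are then proportional to $\alpha_0$, and
\[
b=-\theta'\cdot\alpha_0/|\alpha_0|>0.
\]
Hence $\beta$ is a positive multiple of $\one_\alpha$, with $\alpha$ proportional to $\alpha_0$. Theorem \ref{MNthm}, in the form \eqref{resonance}, finishes the proof.
\end{proof}

\section{Nonvanishing and Localization}\label{proofs}

\subsection{Arbitrary Stability Conditions}
\begin{proof}[Proof of Theorem \ref{main}(i)]
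We first observe that, for $n\gg0$ and every local datum, a simple $(\wh G,c+n\theta)$-module with nonzero invariants is not unstable. If $\wh G$ acts effectively, this follows from Theorem \ref{MNthm}: there are finitely many KN cocharacters $\beta$, and each has $\theta(\beta)<0$. Otherwise some component of $\wh Q$ has no framing, and a central $\one_\alpha$ acts trivially on $\wh W$. Invariants can then exist only if $(c+n\theta)\cdot\alpha=0$, which fails for $n\gg0$.

Suppose that a $(G,c)$-module has no invariants and is not unstable. By Lemma \ref{ample}, its twist by $n\theta$ has invariants for $n\gg0$. Apply Proposition \ref{reduction} to that twist, with $\chi=-n\theta$, and twist back. We get a local datum and a simple admissible $(\wh G,c)$-module $M$ with
\[
M^{\wh G}=0,\qquad M(n\theta)\neq0.
\]
By the observation, $SS(M)$ contains a stable point $y$. Thus $\pm\theta\in\Sigma^\pm(M)$. Also $y\in\wh{\mathcal N}$, since $M$ is admissible.

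Put $r_l^\pm=k_i^\pm$ if $l$ has no loops and $\gamma_l=\epsilon_i$, and put $r_l^\pm=0$ if $l$ has loops. Then $r^\pm\cdot\alpha\leq k^\pm\cdot\iota(\alpha)$ for $\alpha\geq0$. Let $\eta^\pm=\re a^\pm-r^\pm$, computed for the local datum. By \eqref{N}, we have $\eta^\pm\cdot\alpha\geq0$ for every integral $0<\alpha\leq\wh v$ with $\pm\theta\cdot\alpha>0$. Proposition \ref{wall}, with $\xi=\pm\theta$ and $\chi=n\theta$, now shows that $\eta^\pm\in\Sigma^\pm(M)$.

By Proposition \ref{propagation}, $M(U_\nu)=0$ for all allowed $\nu$. But Lemma \ref{localsocle} shows that $y$ satisfies the hypotheses of Lemma \ref{existence}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By (i) and Section \ref{equivariant}, it suffices to show that unstable modules have no invariants. Suppose one does. By Lemma \ref{ample} and Proposition \ref{reduction}, for each $n\gg0$ there are a local datum and a simple admissible $(\wh G,c)$-module $M$ with $M^{\wh G}\neq0$ and $M(n\theta)=0$.

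We claim that $\pm\theta\in\Sigma^\pm(M)$. If not, apply Proposition \ref{wall} with $\xi=(1,\dots,1)$ and $\chi=0$. It gives an integral $\alpha$ with $\mp\theta\cdot\alpha>0$ and $a^\pm\cdot\alpha\geq\frac12(\alpha,\alpha)$. As $a^\mp+u=-a^\pm$, this contradicts \eqref{V} for $\iota(\alpha)$.

Let $r_l^\pm=\wh v_l$ at all vertices without loops, so that every weight is allowed. We may take $n$ so large that, for every local datum, $\re a^\pm\pm n\theta-r^\pm$ lies in the chamber of $\pm\theta$. It then lies in $\Sigma^\pm(M)$. Proposition \ref{propagation}, applied to $M\otimes n\theta$, gives $M=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gldim}]
Nonemptiness of $\X$ does not depend on the generic $\theta$. Choose $\theta$ so that $\theta\cdot\alpha$ has the sign of $\re c\cdot\alpha$ whenever the latter is nonzero. For integral $\alpha$ we then have $a^\pm\cdot\alpha=|c\cdot\alpha|-\frac12u\cdot\alpha$. Since $k^\pm\leq v$, the hypothesis gives \eqref{N} and \eqref{V}.
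\end{proof}

\subsection{Nakajima's Stability Condition}
From now on $\theta=\theta^+$, $a=a^+$ and $k=k^+$.

For a vertex $i$ without loops, let $\wt V_i$ be the sum of $F_i$ and one copy of $V_j$ for each arrow joining $i$ and $j$. It has dimension $u_i+2v_i$. A point of $\mu^{-1}(0)$ gives a complex $V_i\to\wt V_i\to V_i$, and the second map is surjective if the point is stable. The kernel of the first map is a subrepresentation. Hence:
\begin{equation}\label{socle}
\text{if $u_i<0$, every stable point of $\mu^{-1}(0)$ has a subrepresentation of dimension $-u_i\epsilon_i$.}
\end{equation}
At a vertex with loops, $u_i\geq0$ automatically. Therefore $k+u\geq0$.

\begin{lemma}\label{numerical}
Let $b\in\Z_{\geq0}^I$ satisfy $b+u\geq0$. Let $0<\alpha\leq v$, and suppose that the quiver variety for $(v-\alpha,w)$ is nonempty. Then
\[
f(\alpha):=(b+u)\cdot\alpha+\tfrac12(\alpha,\alpha)>0.
\]
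\end{lemma}
\begin{proof}
Put $z=b+u$ and $z'=z+C\alpha=w+b-C(v-\alpha)$. The quiver variety for $(v-\alpha,w+b)$ is nonempty. Suppose $z'_i<0$. By \eqref{socle} we can divide a stable point by a subrepresentation of dimension $-z_i'\epsilon_i$. So this variety stays nonempty when $\alpha$ is replaced by $\alpha-z'_i\epsilon_i$, and the replacement does not change $f(\alpha)$. After finitely many such steps we have $z'\geq0$. Then $f(\alpha)=\frac12(z+z')\cdot\alpha\geq0$.

If equality holds, then $z$, $z'$ and $C\alpha$ vanish on the support of $\alpha$. Off the support, $C\alpha\leq0$. From $0=z\cdot\alpha=(w+b)\cdot\alpha-v\cdot C\alpha$ we see that the support of $\alpha$ has no framing and is joined to no other vertex. Then the framing cannot generate $V$, contrary to $\X\neq\emptyset$.
\end{proof}

\begin{prop}\label{exact}
Let $b$ be as in Lemma \ref{numerical}, and suppose that $a\cdot\alpha\geq b\cdot\alpha$ for all integral $0<\alpha\leq v$. Then every unstable $(G,c)$-module $M$ has $M^G=0$.
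\end{prop}
\begin{proof}
Let $x\in\mu^{-1}(0)$ be unstable. Let $V'$ be the subspace generated by the framing, and put $\alpha=\dim V/V'$. A cocharacter with a limit at $x$ has $V'$ inside its nonnegative weight spaces, so it has at most $|\alpha|$ negative weights. It follows that the KN cocharacter of $x$ is $-\one_\alpha$. Moreover $V'$ is a stable point for $(v-\alpha,w)$.

If $M^G\neq0$, apply Theorem \ref{MNthm} to the submodule generated by a nonzero invariant. By \eqref{resonance}, some such $\alpha$ is integral and satisfies $(a+u)\cdot\alpha+\frac12(\alpha,\alpha)\leq0$. This contradicts Lemma \ref{numerical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(i)]
The hypothesis is \eqref{N}. Combine Theorem \ref{main}(i) with Proposition \ref{exact} for $b=k$, and use Section \ref{equivariant}.
\end{proof}

\subsection{Sharpness}
\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
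We show that $\Gamma_c$ kills a nonzero object. Note that $g_i=0$, since $k_i>0$.

Let $\chi\in\Z_{\geq0}^I$. The semi-invariants of weight $\chi$ have no common zero on the stable locus: take products of determinants of vectors obtained by applying paths to the framing. Lifting them to $\D$ shows that, in $\cE(c)$, the object $M_c$ is a quotient of a sum of copies of $M_{c+\chi}\otimes(-\chi)$. So $\Gamma_{c+\chi}(M\otimes\chi)=0$ implies $\Gamma_c(M)=0$. We may therefore assume that
\[
a_i=k_i-1,\qquad\re a_j\geq k_j\quad(j\neq i).
\]
Proposition \ref{exact} applies with $b=k-\epsilon_i$, so $\Gamma_c(M)=M^G$. It remains to find a module without invariants that is not unstable. By Lemma \ref{ample}, we may make a partial Fourier transform and use the order filtration. Thus we may write
\[
W=\Hom(V_i,\wt V_i)\times W',\qquad G=GL(V_i)\times G'.
\]
Put $\tau=c-\frac12\tr_W$. Then $\tau_i=a_i+u_i+v_i$ is an integer.

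Let $W^\circ\subseteq W$ be the open set where $B\in\Hom(V_i,\wt V_i)$ has kernel of dimension at most $k_i$. Let $Z\subseteq W^\circ$ be the smooth closed subset where equality holds. Taking the image of $B$ gives a locally trivial fibration
\[
\pi:Z\to P=\on{Gr}(v_i-k_i,\wt V_i)\times W',
\]
whose fibers are the $GL(V_i)$-orbits. Let $E=\D_P/\D_P\{\wt\xi+\tau(\xi):\xi\in\fg'\}$. Let $M^\circ$ be the direct image of $\pi^*E$ in $W^\circ$, tensored with $\det_i^{\tau_i}$. Choose a finitely generated submodule $M\subseteq\Gamma(W^\circ,M^\circ)$ that restricts to $M^\circ$. It is a $(G,c)$-module.

We check that $M^G=0$. Let $\mathcal N$ be the normal bundle of $Z$. The sheaf $M^\circ$ is filtered with quotients
\[
\pi^*E\otimes\det\mathcal N\otimes\on{Sym}^m\mathcal N\otimes{\det}_i^{\tau_i},\qquad m\geq0.
\]
The fiber of $\mathcal N$ is $\Hom(\ker B,\on{coker}B)$, of dimension $k_i(u_i+v_i+k_i)$. A cocharacter with weight $1$ on $\ker B$ and $0$ on a complement fixes the point, and acts on this fiber with weight $-1$. On the last three factors above it therefore has weight $k_i(a_i-k_i)-m<0$. Since the fibers of $\pi$ are orbits, none of the quotients has a nonzero $GL(V_i)$-invariant section.

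Finally, by the definition of $k_i$ there is a stable $x\in\mu^{-1}(0)$ lying over $Z$. As a covector it vanishes along the $GL(V_i)$-orbit, so its restriction to $Z$ is the pullback of some $y\in T^*P$. The moment map of $G'$ vanishes at $y$. The point $y$ is the $GL(v_i-k_i)$-orbit of the stable point $x/\ker B$, so its stabilizer in $G'$ is trivial. The moment map is thus a submersion at $y$, and $y\in SS(E)$. Hence $x\in SS(M)$, and $M$ is not unstable.
\end{proof}

\section{Examples: Gieseker Spaces and Wild Quivers}\label{examples}

For the Jordan quiver with $v=n$ and $w=r$, we have $k=0$ and $a=c-r/2$. Theorem \ref{sharp} gives localization whenever
\[
a\notin\Big\{-\frac sm\ \Big|\ s\in\Z_{>0},\ 1\leq m\leq n\Big\}.
\]
This is the exact locus found by Losev \cite{Lo1}. For $r=1$ it is the localization theorem for the spherical Cherednik algebra of type $A$ \cite{GS,KR}, obtained here without category $\mathcal O$.

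Next let $Q$ be any connected quiver without loops and with at least two vertices, and let $w\geq v$. Then $k=v$ and $k_i+u_i>0$ for all $i$. So for $\theta^+$ and integral $a$, localization holds if and only if $a\geq v$.

Finally, let $Q$ have two vertices joined by three arrows, with $w=(1,0)$ and $v=(2,3)$. Then $u=(6,0)$ and $\dim\X=14$. The vectors $(1,3)$ and $(2,1)$ give weights of $L(\omega_1)$, while $(0,3)$ and $(2,0)$ do not. Thus $k=(1,2)$ and $a=(c_1-3,c_2)$. Proposition \ref{exact}, with $b=0$, shows that $\Gamma_c$ is exact for $\re c_1\geq3$ and $\re c_2\geq0$. Corollary \ref{KM} determines the integral parameters at which it is an equivalence.

\begin{corollary}
For this variety and $c\in\Z^2$, localization holds if and only if $c_1\geq4$ and $c_2\geq2$.
\end{corollary}

\end{document}
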